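\documentclass[11pt,reqno]{amsart}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\B}{\mathbf B}
\newcommand{\cJ}{\mathcal J}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\dv}{div}

\title{Explicit bounds for log Fano varieties of given Cartier index}
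\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an effective form of Batyrev's boundedness conjecture, in every
dimension and for every Picard number. For an $n$-dimensional klt pair
$(X,\Delta)$ such that $-r(K_X+\Delta)$ is Cartier, nef and big, we obtain:
\begin{enumerate}
\item the upper bound $(r(n+1))^{2^{n+5}}$ for the anticanonical degree;
\item a lower bound for the $\alpha$-invariant which, up to a logarithm, is
inversely proportional to the degree;
\item the growth rate $\exp(2^{n+o(n)})$ of the maximal degree for fixed $r$.
\end{enumerate}
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

A log Fano pair is a complex projective klt pair $(X,\Delta)$ for which
$L:=-(K_X+\Delta)$ is ample. Batyrev conjectured that log Fano pairs form a
bounded family once the dimension and the Cartier index of $L$ are fixed, and
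Hacon, McKernan and Xu proved this in \cite[Corollary~1.8]{HMX}. The main
point is an upper bound for the degree $L^n$. Their proof, like Birkar's proof
of the Borisov--Alexeev--Borisov conjecture \cite{Bir1,Bir2}, passes through
the ACC for log canonical thresholds and does not produce a value for the
bound. Here we give one.

We fix integers $n\geq2$ and $r\geq1$, and put
\[
 \kappa:=r(n+1).
\]
The \emph{$\alpha$-invariant} $\alpha(X,\Delta)$ is the infimum of the log
canonical thresholds $\lct(X,\Delta;D)$ over all effective $\Q$-divisors
$D\sim_\Q L$.

\begin{theorem}\label{int:main}
Let $(X,\Delta)$ be a projective klt pair of dimension $n$ such that
$L=-(K_X+\Delta)$ is nef and big and $rL$ is Cartier. Then
\[
 L^n\leq\kappa^{2^{n+5}},\qquad \alpha(X,\Delta)\geq\kappa^{-2^{n+5}}.
\]
If $L$ is ample, then $\frac12n(n+1)^2rL$ embeds $X$ as a subvariety of degree
at most $\kappa^{2^{n+5}}$.
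\end{theorem}

For smooth Fano varieties, an explicit bound in all dimensions goes back to
Koll\'ar, Miyaoka and Mori \cite{KMM}, who use the deformation theory of
rational curves. For singular varieties, explicit bounds are known in the
toric case \cite{Hen,LZ,Nill,AKN,BKN}, under hypotheses of Picard number one
type \cite{RC,BY}, for canonical threefolds \cite{Pro,JZZ}, and for canonical
fourfolds \cite{Bir3}. Recently Bie, Du and Yu \cite{BDY} found the optimal
power of $1/\epsilon$ in the degree bound for $\epsilon$-lc Fano varieties of
a fixed dimension. Our concern is the dependence on $n$, and our power of $r$
is not optimal. To our knowledge, no bound explicit in $n$ and valid for all
Picard numbers was available for singular varieties, even Gorenstein canonical
ones.

\medskip

The doubly exponential shape of the bound is forced by weighted projective
spaces, and so is the base $2$ of the inner exponential. Let $\mathsf V(n,r)$
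be the supremum of $L^n$ over the pairs in Theorem~\ref{int:main}.

\begin{corollary}\label{int:growth}
One has $2^{2^{n-1}}\leq\mathsf V(n,r)\leq\kappa^{2^{n+5}}$. In particular,
for fixed $r$,
\[
 \log\log\mathsf V(n,r)=n\log2+O(\log\log n).
\]
\end{corollary}

\medskip

The proof of Theorem~\ref{int:main} rests on the following estimate, or rather
on its version for the fibres of a rational map (Theorem~\ref{thm:fibre}).

\begin{theorem}\label{int:alpha}
For a pair as in Theorem~\ref{int:main}, put $b=(r^2(n+1)^8)^nL^n$. Then
\[
 \alpha(X,\Delta)\geq\frac1{b\log_2b}.
\]
\end{theorem}

The starting point is the argument by which Zhang \cite[Section~1]{Zhang}
bounds the weighted volume of a smooth Fano fibration from below. There,
effective very ampleness supplies coordinates $s_i/s_0$ made of
pluri-anticanonical sections of bounded degree. Their Jacobian is a frame of
the canonical bundle, so their total weight is controlled by the anticanonical
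weight. We use the same two facts with degrees in place of torus weights: a
power of the Jacobian of such coordinates is again a pluri-anticanonical
section of bounded degree. This bounds numbers of critical points, hence Betti
numbers, \emph{linearly} in the degree. Betti numbers in turn bound the
denominators of log canonical thresholds through monodromy. The last principle
is due to Varchenko \cite{Var}, and was used for the canonical bundle formula
by Fujino and Mori \cite{FM}.

To bound the degree we use the successive minima $w_1\leq\dots\leq w_n$ of $L$
at a very general point, introduced by Ambro and Ito \cite{AI}. A large gap
between $w_k$ and $w_{k+1}$ produces a fibration, as in \cite{EKL,HK,Nak}.
The connectedness theorem then bounds $w_{k+1}$ by the inverse
$\alpha$-invariant of the fibre. This use of connectedness follows
\cite{McK,HMX,Bir1}. Because our estimate on the fibre is essentially linear,
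$w_{k+1}$ is essentially at most $w_1\cdots w_k$. The same recursion governs
lattice polytopes with one interior point \cite{Hen,LZ,AKN}.

Section~\ref{sec:coord} collects the facts about anticanonical coordinates.
Section~\ref{sec:lct} bounds log canonical thresholds on fibres and proves
Theorem~\ref{int:alpha}. Section~\ref{sec:minima} constructs the fibration
attached to a gap and bounds the degree of its fibres. Section~\ref{sec:gap}
proves the recursion and deduces Theorem~\ref{int:main} and
Corollary~\ref{int:growth}. Section~\ref{sec:conj} records what remains open.

\section{Anticanonical coordinates and their Jacobians}\label{sec:coord}

If $rL$ is Cartier, nef and big, the base point free theorem shows that it is
the pull-back of an ample Cartier divisor on a crepant klt model. That model
has the same degree and $\alpha$-invariant. We therefore assume from now on
that $L$ is ample. Put
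\[
 H_0=rL,\qquad N_0=\tfrac12n(n+1),\qquad N=(n+1)N_0,\qquad H=NH_0.
\]
Log discrepancies are denoted by $A$ and multiplier ideals by $\cJ$. The
prefix ``sub'' indicates that negative coefficients are allowed.

\begin{lemma}\label{lem:ample}
\begin{enumerate}
\item The divisor $jH_0$ is very ample for every $j\geq N$.
\item If $D\sim_\Q cL$ is effective and $c<(j-nN_0)r+1$, then
$\cJ(X,\Delta+D)\otimes\mathcal O_X(jH_0)$ is globally generated.
\end{enumerate}
\end{lemma}

\begin{proof}
We use the Angehrn--Siu theorem \cite{AS} in the form
\cite[Theorem~5.8]{Kol}: on a projective klt pair, a Cartier divisor
numerically equivalent to $K_X+\Delta+P$ is base point free if $P$ is ample
and $P^{\dim S}\cdot S>N_0^{\dim S}$ for all positive-dimensional subvarieties
$S$. Taking $P=N_0H_0+L$ shows that $N_0H_0$ is base point free.

For $j\geq N$, Kawamata--Viehweg vanishing shows that $(j-N_0)H_0$ is
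$0$-regular with respect to $N_0H_0$. This gives (1) by
\cite[Example~1.8.22]{Laz}. By Nadel vanishing the sheaf in (2) is $0$-regular
with respect to $N_0H_0$, hence globally generated.
\end{proof}

For $j\geq N$ and $s_0,\dots,s_n\in H^0(X,jH_0)$, the Jacobian
\[
 \Jac(s_0,\dots,s_n)=s_0^{n+1}\,d(s_1/s_0)\wedge\dots\wedge d(s_n/s_0)
\]
is a regular section of $K_X+(n+1)jH_0$ on the smooth locus of $X$.

\begin{lemma}\label{lem:jac}
Suppose that this Jacobian is nonzero, and let $J$ be its divisor on $X$.
\begin{enumerate}
\item $r(J+\Delta)$ is the divisor of a section of $(r(n+1)j-1)H_0$.
\item If the $s_i$ have no common zero, then $\Sing X\subset\Supp J$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from $r(K_X+\Delta)=-H_0$. In (2), $J$ is the ramification
divisor of a finite morphism $X\to\PP^n$. By purity of the branch locus, this
morphism is \'etale outside $J$.
\end{proof}

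We shall also use two standard theorems.

\emph{B\'ezout's inequality} \cite[Chapter~12]{Ful}. Given $k$ ample effective
Cartier divisors on a projective variety of dimension $k$, the sum of the
multiplicities of the isolated points of their intersection is at most their
intersection number.

\emph{The connectedness theorem} \cite[Theorem~7.4]{Kol}. Let $D\sim_\Q cL$ be
effective with $c<1$, and write the pull-back of $K_X+\Delta+D$ to a log
resolution as $K+\Gamma$. Then the union of the components of $\Gamma$ with
coefficient at least $1$ is connected.

\section{Log canonical thresholds on fibres}\label{sec:lct}

Let $\pi:X'\to X$ be a log resolution, with
$K_{X'}+\Theta=\pi^*(K_X+\Delta)$. Let $f:X'\to Z$ be a surjective morphism
with connected fibres onto a smooth projective variety of dimension $p=n-k$,
where $1\leq k\leq n$. For a general point $o\in Z$ put
\begin{equation}\label{eq:setting}
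 Y=f^{-1}(o),\qquad \Theta_Y=\Theta|_Y,\qquad G=\pi(Y),\qquad V=L^k\cdot G.
\end{equation}
Then $(X',\Theta)$ is log smooth over a neighbourhood of $o$, and
$(Y,\Theta_Y)$ is sub-klt. The map $\pi$ is an isomorphism at the generic
point of $Y$, and $G\not\subset\Sing X\cup\Supp\Delta$. Restriction to $Y$
always means restriction of the pull-back by $\pi$.

\begin{theorem}\label{thm:fibre}
Assume that sections of $H$ vanishing on $G$ generate the ideal of $G$ at its
generic point. Put
\[
 b_G=(r^2(n+1)^8)^kV.
\]
If $D\sim_\Q\epsilon L$ is effective, $G\not\subset\Supp D$, and
$\epsilon\leq1/(b_G\log_2b_G)$, then $(Y,\Theta_Y+D|_Y)$ is sub-klt.
\end{theorem}

Note that $b_G\geq3^8$, since $r^kV$ is a positive integer.

\subsection{Monodromy and critical points}

The next two lemmas are classical in substance; compare \cite{Var,FM} and
\cite{STV}. We include proofs of the forms that we need.

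\begin{lemma}\label{lem:monodromy}
Let $W$ be a smooth projective variety of dimension $k\geq1$, with a nonzero
holomorphic $k$-form $\Omega$, a nonconstant morphism $h:W\to\PP^1$ and a
dense Zariski open subset $W^\circ$. Suppose that the Betti number
$b_{k-1}(W^\circ\cap h^{-1}(t))$ is at most $\beta$ for general $t$. Then
\[
 \gamma_0:=\sup\Bigl\{\gamma\geq0:\int_W|h|^{-2\gamma}|\Omega|^2<\infty\Bigr\}
 \geq\frac1{\beta\log_2(4\beta)}.
\]
\end{lemma}

\begin{proof}
A log resolution shows that $\gamma_0$ is a positive rational number. Let $q$
be its denominator. We work over a small punctured disc about $0$, where the
pair $(W,W^\circ)$ is topologically locally trivial. Put $W_t=h^{-1}(t)$ and
$\omega_t=(\Omega/dh)|_{W_t}$. The images of
\[
 H_c^{k-1}(W^\circ\cap W_t,\Q)\longrightarrow H^{k-1}(W_t,\Q)
\]
form a local system $\mathbb V$, of rank at most $\beta$ by Poincar\'e
duality. The projective set $W_t\setminus W^\circ$ has dimension at most
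$k-2$, so the Hodge piece $F^{k-1}$ of its cohomology is zero. Hence
$[\omega_t]\in\mathbb V_t\otimes\C$.

The monodromy $T$ of $\mathbb V$ is quasi-unipotent. Let $T_u$ be its
unipotent part, and choose a flat multivalued basis $v_i$ of generalized
eigenvectors, with eigenvalues $e^{-2\pi\sqrt{-1}\lambda_i}$,
$0\leq\lambda_i<1$. The sections
\[
 \tilde v_i=t^{\lambda_i}
 \exp\Bigl(-\frac{\log t}{2\pi\sqrt{-1}}\log T_u\Bigr)v_i
\]
are single-valued. By regularity of the Gauss--Manin connection \cite{Del},
$[\omega_t]=\sum a_i(t)\tilde v_i$ with each $a_i$ meromorphic at $0$.

The cup product is flat and $T$-invariant. So the pairing of $\tilde v_i$ with
the conjugate of $\tilde v_j$ vanishes if $\lambda_i\neq\lambda_j$, and
otherwise equals $|t|^{2\lambda_i}$ times a polynomial in $\log|t|$. The mean
of $\int_{W_t}|\omega_t|^2$ over the circle $|t|=\rho$ is therefore a nonzero
convergent series
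\[
 \sum_\mu\rho^{2\mu}P_\mu(\log\rho).
\]
Here the $P_\mu$ are polynomials of bounded degree, and the exponents $\mu$
are bounded below and lie in $\bigcup_i(\lambda_i+\Z)$. If $\mu_0$ is the
least exponent with $P_{\mu_0}\neq0$, Fubini's theorem gives
$\gamma_0=\mu_0+1$. Thus $T$ has a primitive $q$-th root of unity as an
eigenvalue. As $T$ is rational, Euler's function satisfies
$\varphi(q)\leq\beta$.

If $q$ has $l$ distinct prime factors, then $\varphi(q)\geq2^{l-1}$ and
$q/\varphi(q)\leq\prod_{i=1}^l(i+1)/i=l+1$. Hence
$q\leq\beta(2+\log_2\beta)$, and $\gamma_0\geq1/q$ proves the lemma.
\end{proof}

\begin{lemma}\label{lem:cells}
Let $U$ be a smooth closed subvariety of an affine space, of pure dimension
$d\geq1$. A general linear function has a finite number $\nu$ of critical
points on $U$, all nondegenerate. Every unramified covering of $U$ of degree
at most $m$ has $d$-th Betti number at most $m\nu$.
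\end{lemma}

\begin{proof}
The first assertion is Sard's theorem for the conormal map. Take a Whitney
stratification of the projective closure $\overline U$ in which $U$ is a union
of strata. For a general linear function $l$, the axis of the pencil
$\{l=c\}$ is transverse, inside the hyperplane at infinity, to the strata at
infinity. The closure of the graph of $l$ in $\overline U\times\C$ is then
Whitney stratified, and its projection to $\C$ is proper and is a stratified
submersion near infinity.

By Thom's isotopy lemma and the local theory of a nondegenerate critical
point, $U$ is obtained up to homotopy from a general fibre of $l$ by attaching
$\nu$ cells of dimension $d$. That fibre is smooth and affine, so it has the
homotopy type of a complex of dimension at most $d-1$. A covering of degree at
most $m$ thus has the homotopy type of a complex with at most $m\nu$ cells of
dimension $d$.
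\end{proof}

\subsection{Sections of bounded degree}

Put $j=nN$ and $m=rj$, and let $M=nH=jH_0=mL$.

\begin{proposition}\label{prop:section}
Under the hypothesis on $G$ in Theorem~\ref{thm:fibre}, let $s\in H^0(X,M)$ be
a section that does not vanish identically on $G$. Then every prime divisor
$E$ over $Y$ satisfies
\[
 \ord_E(s|_Y)\leq\tfrac14\,b_G\log_2b_G\cdot A_{Y,\Theta_Y}(E).
\]
\end{proposition}

\begin{proof}
\emph{Step 1: a pluricanonical form.} Choose a point $y_0\in Y$ at which the
local threshold of $s|_Y$ with respect to $(Y,\Theta_Y)$ is smallest. Take
$\sigma\in H^0(X,M)$ general. Then $\sigma$ does not vanish at $y_0$, the
function $h=s/\sigma$ is nonconstant on $Y$, and
$(Y,\Theta_Y+\frac1m\dv\sigma|_Y)$ is sub-klt.

We view $\sigma^{-1}$ as a rational $m$-canonical form on $X$, with divisor
$-m\Delta-\dv\sigma$. Let $z_1,\dots,z_p$ be coordinates on $Z$ centred at
$o$, and put
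\[
 \Psi=\frac{\sigma^{-1}}{(dz_1\wedge\dots\wedge dz_p)^m}\Big|_Y.
\]
This is a rational $m$-canonical form on $Y$ with divisor
$-m\Theta_Y-\dv\sigma|_Y$. Hence $\int_Y|\Psi|^{2/m}<\infty$. Looking near
$y_0$, we also see that
\begin{equation}\label{eq:lct-int}
 \int_Y|h|^{-2\gamma}|\Psi|^{2/m}<\infty
 \quad\Longrightarrow\quad
 \lct(Y,\Theta_Y;\dv s|_Y)\geq\gamma.
\end{equation}

\emph{Step 2: an affine open subset of $G$.} Choose
$\sigma_1,\dots,\sigma_p\in H^0(X,M)$ generating the ideal of $G$ at its
generic point. As $o$ is general, they extend to holomorphic families
$\sigma_i(a)\in H^0(X,M)$, for $a$ near $o$, with $\sigma_i(a)$ vanishing on
$f^{-1}(a)$. Put
\[
 \lambda=\det\bigl(\partial\sigma_i/\partial a_l\bigr)(o)\in H^0(X,pM).
\]
Differentiating the identity $\sigma_i(f(x))(x)=0$ shows that, at a general
point of $G$,
\begin{equation}\label{eq:lambda}
 d(\sigma_1/\sigma)\wedge\dots\wedge d(\sigma_p/\sigma)
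 =\pm(\lambda/\sigma^p)\,dz_1\wedge\dots\wedge dz_p.
\end{equation}
In particular $\lambda|_G\neq0$. When $p=0$ we set $\lambda=1$.

Let $\rho_0$ be the section that Lemma~\ref{lem:jac} associates with $n+1$
general sections of $M$. Let $\rho_1$ be the one associated with
$\sigma,\sigma_1,\dots,\sigma_p$ and $k$ further general sections of $M$.
Neither vanishes identically on $G$. Put
\[
 g=\sigma\lambda\rho_0\rho_1\in H^0(X,eH_0),\qquad
 N\leq e\leq3r(n+1)j,\qquad U=G\setminus\{g=0\}.
\]
The set $U$ lies in the smooth locus of $X$ and is disjoint from $\Delta$.
Along $U$ the functions $\sigma_i/\sigma$ have independent differentials, so
$U$ is smooth and is locally their zero set. By \eqref{eq:lambda}, $\Psi$ has
neither zeros nor poles on $U$. By Lemma~\ref{lem:ample}(1), the functions
$\tau/g$ with $\tau\in H^0(X,eH_0)$ embed $U$ as a closed subvariety of an
affine space.

\emph{Step 3: counting critical points.} For general $t$, the set
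$U_t=U\cap\{h=t\}$ is smooth of pure dimension $d=k-1$. If $d\geq1$, let $\nu$
be the number of critical points of $\tau/g$ on $U_t$ for general $\tau$. If
$d=0$, let $\nu$ be the number of points of $U_t$. We claim that
\begin{equation}\label{eq:count}
 \nu\leq j\,((n+1)e)^{k-1}\,H_0^k\cdot G.
\end{equation}
For $d=0$ this is B\'ezout's inequality.

For $d\geq1$, choose $\tau_1,\dots,\tau_d\in H^0(X,eH_0)$ such that the
$\tau_i/g$ are coordinates on $U_t$ at every critical point. As $\sigma$
divides $g$, each of the $n$ functions
\[
 \sigma_1/\sigma,\ \dots,\ \sigma_p/\sigma,\quad h,\quad\tau/g,\quad
 \tau_l/g\ \ (l\neq i)
\]
is a section of $eH_0$ divided by $g$. Let $J_i$ be the divisor of the
corresponding Jacobian. Near a critical point, $J_i$ is defined by the partial
derivative of $\tau/g$ with respect to $\tau_i/g$, in the coordinate system
$(\sigma_l/\sigma,h,\tau_l/g)$ on $X$. The critical points are nondegenerate,
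so they are isolated points of
\[
 G\cap\{s=t\sigma\}\cap J_1\cap\dots\cap J_d.
\]
Now apply B\'ezout's inequality on $G$ to $\{s=t\sigma\}$ and the ample
Cartier divisors $r(J_i+\Delta)\sim(r(n+1)e-1)H_0$. Each critical point has
multiplicity at least $r^d$, which proves \eqref{eq:count}.

\emph{Step 4: conclusion.} Let $W^\circ\to U$ be a connected component of the
\'etale covering on which $\Psi$ acquires an $m$-th root $\Omega$. Its degree
is at most $m$. Let $W$ be a smooth projective compactification on which $h$
is a morphism. The form $\Omega$ is square integrable by Step~1, so it is
holomorphic on $W$. Since $j\leq(n+1)^4/2$, Lemma~\ref{lem:cells} and
\eqref{eq:count} give
\[
 b_{k-1}(W^\circ\cap h^{-1}(t))\leq m\nu
 \leq rj^2\,\bigl(3r(n+1)^2j\bigr)^{k-1}\,r^kV\leq b_G/4.
\]
The proposition follows from Lemma~\ref{lem:monodromy} with $\beta=b_G/4$ and
\eqref{eq:lct-int}.
\end{proof}

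\subsection{Arbitrary \texorpdfstring{$\Q$}{Q}-divisors}

\begin{proof}[Proof of Theorem~\ref{thm:fibre}]
Let $D\sim_\Q L$ be effective with $G\not\subset\Supp D$, and let $E$ be a
prime divisor over $Y$. It suffices to prove that
\begin{equation}\label{eq:goal}
 \ord_E(D|_Y)\leq\bigl(1+\tfrac14b_G\log_2b_G\bigr)A_{Y,\Theta_Y}(E).
\end{equation}
Let $D_0$ be the sum of the divisors of $p$ sections of $H$ that generate the
ideal of $G$ at its generic point. For $0<\delta<1$, the ideal
\[
 \cJ_\delta=\cJ\bigl(X,\Delta+(1-\delta)(D_0+D)\bigr)
\]
is trivial at that point, because $D_0$ has normal crossings there. We have
$D_0+D\sim_\Q(pNr+1)L$ and $j\geq(p+1)N$. So Lemma~\ref{lem:ample}(2) provides
a section $s_\delta$ of $\cJ_\delta\otimes M$ that does not vanish identically
on $G$.

Near each point of $Y$, the pair $(X',\Theta)$ is analytically a product of an
open subset of $(Y,\Theta_Y)$ with a polydisc having coordinates
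$z_1,\dots,z_p$. On the product of a model containing $E$ with this polydisc,
let $v$ be the monomial valuation with weight $1$ along $E$ and a large
integer weight $K$ on each $z_i$. Then
\[
 A_{X,\Delta}(v)=pK+A_{Y,\Theta_Y}(E),\qquad v(D_0)\geq pK,\qquad
 v(s_\delta)\leq\ord_E(s_\delta|_Y).
\]
Also $v(D)=\ord_E(D|_Y)$ once $K$ is large, independently of $\delta$. The
valuative description of $\cJ_\delta$ now gives
\[
 \ord_E(s_\delta|_Y)\geq
 (1-\delta)\bigl(pK+\ord_E(D|_Y)\bigr)-pK-A_{Y,\Theta_Y}(E).
\]
Apply Proposition~\ref{prop:section} to $s_\delta$ and let $\delta\to0$. This
proves \eqref{eq:goal}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{int:alpha}]
Take $Z$ to be a point in Theorem~\ref{thm:fibre}. Then $G=X$, and the
hypothesis on its ideal is vacuous.
\end{proof}

\section{Successive minima and fibrations}\label{sec:minima}

Fix a countable algebraically closed subfield $k_0\subset\C$ over which
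$(X,\Delta)$ is defined. A point is \emph{very general} if it lies on no
proper subvariety defined over $k_0$. Any two such points of $X$ are conjugate
under $\operatorname{Aut}(\C/k_0)$.

For $\ell\in r\Z_{>0}$ and $x$ very general, put
\[
 R_\ell=H^0(X,\ell L),\qquad R_\ell^\mu(x)=\{s\in R_\ell:\mult_xs\geq\mu\}.
\]
For $t>0$, let $\B_t(x)$ be the common zero set of the spaces
$R_\ell^{t\ell}(x)$ over all $\ell$. It is the base locus of
$R_\ell^{t\ell}(x)$ for every sufficiently divisible $\ell$. It contains $x$,
is defined over $k_0(x)$, increases with $t$, and equals $X$ for large $t$.
Following \cite{AI}, with the order of the indices reversed, define
\[
 w_i=\inf\{t>0:\dim_x\B_t(x)\geq i\},\qquad 1\leq i\leq n.
\]
These numbers do not depend on $x$.

\subsection{Differentiation and a monomial count}

The first lemma is the differentiation argument of Ein, K\"uchle and
Lazarsfeld \cite{EKL}. The second refines the volume estimate of \cite{AI} by
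keeping track of multiplicities.

\begin{lemma}\label{lem:diff}
If $s\in R_\ell^\mu(x)$, then $s$ has multiplicity at least $\mu-t\ell$ along
every irreducible component of $\B_t(x)$ through $x$.
\end{lemma}

\begin{proof}
The spaces $R_\ell^\mu(x')$ form a vector bundle for $x'$ near $x$. Extend $s$
to a holomorphic section $s(x')$ of this bundle. A derivative of order
$i\leq\mu-t\ell$ with respect to $x'$ lies in $R_\ell^{\mu-i}(x')$, so it
vanishes on $\B_t(x')$ for very general $x'$.

Let $\Gamma\subset X\times X$ be the closure over $k_0$ of the product of
$\{x\}$ with the given component. It contains $(x,x)$, hence the diagonal, so
it dominates both factors. The above derivatives of $s(x')(y)$ vanish on
$\Gamma$. Since $\Gamma$ dominates the second factor, the $x'$-directions span
its normal space at a general point. Thus $s(x')(y)$ has multiplicity at least
$\mu-t\ell$ along $\Gamma$. Restricting to $x'=x$ can only raise the
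multiplicity.
\end{proof}

\begin{lemma}\label{lem:box}
One has $L^n\leq n!\,w_1\cdots w_n$. Moreover, for $u>0$ and $1\leq k<n$,
\[
 \limsup_{\ell\to\infty}\frac{n!}{\ell^n}\dim R_\ell/R_\ell^{u\ell}(x)
 \leq\frac{n!}{(n-k)!}\,w_1\cdots w_k\,u^{n-k}.
\]
\end{lemma}

\begin{proof}
Take $t_i>w_i$. The tangent cone at $x$ of $\B_{t_i}(x)$ has dimension at
least $i$. So we can choose linearly independent lines in $T_xX$, with the
$i$-th line in the $i$-th cone. Use them as the axes of coordinates
$\zeta_1,\dots,\zeta_n$.

Let $s\in R_\ell$ have multiplicity $\mu$ at $x$ and leading form $P$. By
Lemma~\ref{lem:diff}, the derivatives of $s$ of order less than $\mu-t_i\ell$
vanish on $\B_{t_i}(x)$ near $x$. The same derivatives of $P$ therefore vanish
on the $i$-th axis, which means that $\deg_{\zeta_i}P\leq t_i\ell$. Hence
\[
 \dim R_\ell/R_\ell^{u\ell}(x)\leq
 \#\{\nu\in\Z_{\geq0}^n:|\nu|<u\ell,\ \nu_i\leq t_i\ell\text{ for all }i\}.
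\]
Both assertions follow on letting $\ell\to\infty$ and then $t_i\to w_i$, the
first with $u$ large.
\end{proof}

\subsection{The fibration attached to a gap}

\begin{proposition}\label{prop:fibration}
Let $1\leq k<n$ and $p=n-k$. Let $t,u$ be rational numbers with
\[
 w_k<t,\qquad nt\leq u<w_{k+1},\qquad u\geq2.
\]
There is a fibration $f:X'\to Z$ as in Section~\ref{sec:lct}, defined over
$k_0$, such that the fibre $G$ through a very general point $x$ has the
following properties, in the notation \eqref{eq:setting}.
\begin{enumerate}
\item $V\leq3n^kw_1\cdots w_k$.
\item $\dim R_\ell/R_\ell^{u\ell}(x)\geq(\frac13Vu^p+o(1))\,\ell^n/n!$ as
$\ell\to\infty$.
\item Sections of $H$ vanishing on $G$ generate the ideal of $G$ at its
generic point.
\end{enumerate}
\end{proposition}

\begin{proof}
Both $\B_t(x)$ and $\B_u(x)$ have dimension $k$ at $x$. Let $G$ be a
$k$-dimensional component of $\B_t(x)$ through $x$. It is also a component of
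$\B_u(x)$.

Let $y\in G$ be generic over the algebraic closure of $k_0(x)$. Then $y$ is
very general in $X$, since it specializes to $x$, and it lies on no other
component of $\B_u(x)$. As $u\geq2t$, Lemma~\ref{lem:diff} gives
$R_\ell^{u\ell}(x)\subset R_\ell^{t\ell}(y)$, so $\B_t(y)\subset\B_u(x)$.
Hence $G$ is the only $k$-dimensional component of $\B_t(y)$ through $y$.

By conjugation, every very general point $x$ lies on a unique such component
$G_x$, which is then defined over $k_0(x)$. We have shown that $G_y=G_x$ for
generic $y\in G_x$. The rational map $x\mapsto[G_x]$ to the Chow variety
therefore has the $G_x$ as its general fibres. Resolving this map and its
image gives $f$.

Let $\ell$ be sufficiently divisible, and let $\mathfrak a$ be the base ideal
of $R_\ell^{u\ell}(x)$. At the generic point of $G$, this ideal is primary to
the maximal ideal $\mathfrak m$, and
$\mathfrak a\subset\mathfrak m^{(u-t)\ell}$ by Lemma~\ref{lem:diff}. Its log
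canonical threshold there is $c/\ell$, where $c\leq p/(u-t)\leq n$. The
multiplier ideal of $\mathfrak a^{c/\ell}$ equals $\mathfrak m$ at that point.
It is also the multiplier ideal of a general $\Q$-divisor $D\sim_\Q cL$ formed
from $R_\ell^{u\ell}(x)$. Since $c<N_0r+1$, Lemma~\ref{lem:ample}(2) with
$j=N$ proves (3).

Let $P_\ell$ be the moving part of $R_\ell^{u\ell}(x)$ on a resolution of
$\mathfrak a$. Intersect $p$ general members of this system with $k$ general
members of $|\ell L|$. Outside $\B_u(x)$ there are $P_\ell^p\cdot(\ell L)^k$
isolated points of intersection. On $G$ there are $\ell^kV$ isolated points,
each of multiplicity at least $((u-t)\ell)^p$. We have
$P_\ell^p\cdot(\ell L)^k\geq P_\ell^n$, because both divisors are nef and
$\ell L-P_\ell$ is effective. B\'ezout's inequality yields
\[
 L^n\geq P_\ell^n/\ell^n+V(u-t)^p.
\]

As $u<w_n$, the divisor $L-uE_x$ on the blow-up of $x$, with exceptional
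divisor $E_x$, is big. By Fujita approximation \cite[Theorem~11.4.11]{Laz},
the supremum of $P_\ell^n/\ell^n$ is its volume. Thus
\[
 \lim_{\ell\to\infty}\frac{n!}{\ell^n}\dim R_\ell/R_\ell^{u\ell}(x)
 \geq V(u-t)^p\geq(1-1/n)^{n-1}Vu^p\geq\tfrac13Vu^p.
\]
This is (2), and comparison with Lemma~\ref{lem:box} gives (1).
\end{proof}

\section{The gap estimate and the degree bound}\label{sec:gap}

We shall use the following divisor twice. Let $0<u<w_n$ be rational. Some
nonzero section in some $R_\ell$ has multiplicity at least $u\ell$ at a very
general point $x_2$. Scaling its divisor, we obtain
\begin{equation}\label{eq:D2}
 0\leq D_2\sim_\Q(n/u)L,\qquad\mult_{x_2}D_2\geq n.
\end{equation}
The blow-up of $x_2$ is a non-klt place of $(X,\Delta+D_2)$.

\subsection{Bounds for the successive minima}

\begin{lemma}\label{lem:first}
One has $w_1\leq2n$.
\end{lemma}

\begin{proof}
Suppose that $2n<u<w_1$ with $u$ rational. Fix $D_2$ as in \eqref{eq:D2}, and
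take a very general point $x\notin\Supp D_2$. It is isolated in $\B_u(x)$. An
average of general members of $R_\ell^{u\ell}(x)$ gives
$D_1\sim_\Q(n/u)L$ such that $x$ is an isolated point of the non-klt locus of
$(X,\Delta+D_1+D_2)$. This locus also contains $x_2$, which contradicts the
connectedness theorem.
\end{proof}

For the later minima, the boundary $\Theta_Y$ may have negative coefficients,
so inversion of adjunction from $Y$ is not available. We instead construct a
log canonical place over $G$ whose different can be written down.

\begin{proposition}[Gap estimate]\label{prop:gap}
Let $1\leq k<n$, and let $b\geq2$ satisfy
$b\geq\kappa^{9k+1}w_1\cdots w_k$. Then
\[
 w_{k+1}\leq\max\{nw_k,\ 4n^{k+2}b\log_2b\}.
\]
\end{proposition}

\begin{proof}
Suppose not. Choose $t,u$ as in Proposition~\ref{prop:fibration} with
\begin{equation}\label{eq:ularge}
 u>4n^{k+2}b\log_2b,
\end{equation}
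and let $f:X'\to Z$ be the resulting fibration. Fix $D_2$ as in
\eqref{eq:D2}. Take a very general point $x\notin\Supp D_2$, and use the
notation \eqref{eq:setting} with $o=f(x)$. By
Proposition~\ref{prop:fibration}, Theorem~\ref{thm:fibre} applies to $G$, and
$b_G\leq b$.

\emph{Step 1: a section with large exponent.} Choose rational functions
$z_1,\dots,z_p$ on $Z$, defined over $k_0$, which are local coordinates at
$o$, and subtract their values at $o$. Complete them to coordinates $(z,y)$ at
a general point of $Y$. For $a$ near $o$ and $0\neq s\in R_\ell$, expand
\[
 \pi^*s=\sum_{\nu\in\Z_{\geq0}^p}(z-a)^\nu s_\nu(a;y).
\]
Order the exponents first by total degree and then lexicographically. The
\emph{exponent of $s$ at $a$} is the least $\nu$ with
$s_\nu(a;\cdot)\not\equiv0$.

The conormal bundle of $Y$ is trivial, so the leading coefficient at $o$ is a
global section of $\ell L|_Y$. Each exponent therefore accounts for at most
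$h^0(Y,\ell L|_Y)=(V+o(1))\ell^k/k!$ dimensions of $R_\ell$. A section whose
exponent has degree at least $u\ell$ lies in $R_\ell^{u\ell}(x)$. By
Proposition~\ref{prop:fibration}(2), the number of exponents of degree less
than $u\ell$ that occur at $o$ is at least
\[
 \Bigl(\frac{k!\,u^p}{3\,n!}+o(1)\Bigr)\ell^p.
\]
Put $K=\lceil u\ell/(3n^{k+2})\rceil$. The number of
$\nu\in\Z_{\geq0}^p$ with $|\nu|<u\ell$ and $\min_i\nu_i\leq K$ is at most
\[
 \Bigl(\frac{p^2\,u^p}{3n^{k+2}\,p!}+o(1)\Bigr)\ell^p.
\]
We have $p^2\binom nk<n^{k+2}$. So for large $\ell$ some $s\in R_\ell$ has an
exponent $\beta$ at $o$ with $\beta\geq(K+1)\one$ componentwise, where
$\one=(1,\dots,1)$. Fix such $\ell$ and $s$.

\emph{Step 2: prescribing the initial form.} Since $o$ is very general, the
sections whose exponent at $a$ is at least $\beta$ in our order form, together
with zero, a vector bundle near $o$. Extend $s$ to a holomorphic section
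$s(a)$ of this bundle. Choose a primitive vector $\theta\in\Z_{>0}^p$ such
that $\theta\cdot\nu>\theta\cdot\beta$ for every $\nu$ that follows $\beta$ in
the order. A suitable rational perturbation of $\one$, rescaled, has this
property. With the weights $\theta$ on $z-a$, the initial form of $s(a)$ is
$(z-a)^\beta\tau(a;y)$, where $\tau:=\tau(o;\cdot)\neq0$.

Let $i\geq1$ and $0\leq\nu\leq i\beta$ componentwise. The derivative
$\partial_a^{\,i\beta-\nu}(s(a)^i)$ at $a=o$ belongs to $R_{i\ell}$. Its
initial form is a nonzero constant times $z^\nu\tau^i$, since all other terms
produced by the differentiation have larger weight. Taking $i=1$ and $\nu=0$,
we find $s_0\in R_\ell$ with $s_0|_Y=\tau$.

Choose a basis $e_1,\dots,e_p$ of $\Z^p$ with $\theta\cdot e_l=0$ for $l<p$
and $\theta\cdot e_p=1$. Put
\[
 \xi_l=z^{e_l}\ \ (l<p),\qquad\zeta=z^{e_p},\qquad
 \phi=\prod_{l<p}(\xi_l-\xi_l^{-1}).
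\]
For large $i\geq2$, every exponent of $z^{iK\one}\phi$ lies between $0$ and
$i\beta$. A linear combination of the above derivatives therefore gives
$\tilde s\in R_{i\ell}$ with
\begin{equation}\label{eq:initial}
 \pi^*\tilde s=z^{iK\one}\bigl(\phi\,\tau^i+O(\zeta)\bigr).
\end{equation}

\emph{Step 3: adjunction and connectedness.} Put
\[
 D_1=\frac1{iK}\dv\tilde s,\qquad D=\frac1K\dv s_0+D_2.
\]
Both $D_1+D_2$ and $D$ are $\Q$-linearly equivalent to $\epsilon L$, where by
\eqref{eq:ularge}
\[
 \epsilon=\frac\ell K+\frac nu\leq\frac{4n^{k+2}}u<\frac1{b\log_2b}<1.
\]
The support of $D$ does not contain $G$. By Theorem~\ref{thm:fibre}, the
sub-pair $(Y,\Theta_Y+D|_Y)$ is sub-klt.

Let $F$ be the divisor over $X'$ given by the monomial valuation with weights
$\theta$ on $z$. In the coordinates $(\xi,\zeta,y)$ it is $\{\zeta=0\}$. It is
birational to $Y\times(\C^*)^{p-1}$, and its centre on $X$ is $G$. Up to sign,
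\[
 dz_1\wedge\dots\wedge dz_p
 =z^{\one}\,\frac{d\zeta}\zeta\wedge\bigwedge_{l<p}\frac{d\xi_l}{\xi_l}.
\]
Together with \eqref{eq:initial}, this shows that $F$ has log discrepancy zero
for $(X,\Delta+D_1+D_2)$.

Write the pull-back of $K_X+\Delta+D_1+D_2$ as $K+\Gamma$ on a log resolution
that contains $F$ and dominates the blow-up of $x_2$. Taking the Poincar\'e
residue along $\zeta=0$ in the last two formulas, we find that
$(F,(\Gamma-F)|_F)$ is crepant birational to the product
\[
 (Y,\Theta_Y+D|_Y)\times
 \Bigl(\PP^1,\ \bigl(1-\tfrac1{iK}\bigr)([0]+[\infty])
 +\tfrac1{iK}([1]+[-1])\Bigr)^{p-1}.
\]
This product is sub-klt. As $\Gamma$ has simple normal crossings, no other
component of $\Gamma$ with coefficient at least $1$ meets $F$. But the
exceptional divisor of the blow-up of $x_2$ is such a component, and it is
different from $F$. This contradicts the connectedness theorem.
\end{proof}

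\subsection{Solving the recursion}

\begin{proof}[Proof of Theorem~\ref{int:main}]
Put $S_k=2^{k+5}-11k-22$, so that $S_1=31$ and $S_{k+1}=2S_k+11k+11$. We claim
that for $1\leq k\leq n$,
\begin{equation}\label{eq:induction}
 w_k\leq\kappa^{S_k},\qquad w_1\cdots w_k\leq\kappa^{S_k}.
\end{equation}
For $k=1$ this follows from Lemma~\ref{lem:first}. Assume it for some $k<n$,
and apply Proposition~\ref{prop:gap} with $b=\kappa^{S_k+9k+1}$. Since
$\kappa\geq3$, we have $4n^{k+2}\leq\kappa^{k+4}$ and
$\log_2b\leq2^{k+5}\log_2\kappa\leq\kappa^{k+6}$. Hence
\[
 w_{k+1}\leq\kappa^{S_k+11k+11},
\]
which proves \eqref{eq:induction} for $k+1$.

By Lemma~\ref{lem:box},
\[
 L^n\leq n!\,\kappa^{S_n}\leq\kappa^{S_n+n}\leq\kappa^{2^{n+5}}.
\]
The very ample divisor $H=rNL$ has degree
$(rN)^nL^n\leq\kappa^{S_n+4n}\leq\kappa^{2^{n+5}}$. Finally, the number $b$ in
Theorem~\ref{int:alpha} is at most $\kappa^{S_n+9n}$, so
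\[
 \alpha(X,\Delta)^{-1}\leq\kappa^{S_n+9n}\,\kappa^{n+6}\leq\kappa^{2^{n+5}}.
 \qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{int:growth}]
Only the lower bound remains, and it is a classical example; see
\cite{Hen,Nill}. Let $a_1=2$ and $a_{i+1}=a_1\cdots a_i+1$ be the Sylvester
numbers, and put $d=a_1\cdots a_n$. Then $d\geq2^{2^{n-1}}$ and
$\sum_{i\leq n}1/a_i=1-1/d$. The weights of
\[
 X=\PP(1,d/a_1,\dots,d/a_n)
\]
divide $d$ and add up to $d$. So $X$ is a Gorenstein klt Fano variety with
$-K_X=\mathcal O(d)$, and
\[
 (-K_X)^n=d^n\Big/\prod_{i=1}^n(d/a_i)=d.\qedhere
\]
\end{proof}

In this example the coordinate of weight one shows that
$\alpha(X)\leq1/d=1/(-K_X)^n$. Thus both estimates in Theorem~\ref{int:main}
have the correct doubly exponential order.

\section{Conjectures}\label{sec:conj}

Our bound is not sharp. Besides the numerical constant, the factor $\log n$ in
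$\log\mathsf V(n,1)=O(2^n\log n)$ should be unnecessary. In the Gorenstein
case the expected answer is the following; see \cite{Nill,AKN}. It holds for
toric varieties by \cite{BKN}.

\begin{conjecture}
A Gorenstein canonical Fano variety of dimension $n\geq4$ has degree at most
$2(a_n-1)^2$, where $a_n$ is the $n$-th Sylvester number.
\end{conjecture}

A pair of Cartier index $r$ is $\frac1r$-lc, so it is natural to ask for the
same kind of estimate with no assumption on the index.

\begin{conjecture}
There is an absolute constant $C$ such that every $\epsilon$-lc log Fano pair
of dimension $n$, with $0<\epsilon\leq1$, satisfies
$L^n\leq(2/\epsilon)^{C2^n}$.
\end{conjecture}

Our argument does not reach this statement. The Cartier index is what supplies
the coordinates of bounded degree in Lemmas~\ref{lem:ample} and~\ref{lem:jac},
and we have no explicit substitute for them on an $\epsilon$-lc pair.

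\end{document}
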